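\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\DD{\mathbb{D}}
\newcommand\BB{\mathbb{B}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand{\an}[1]{\langle #1\rangle}
\newcommand{\defin}[1]{\textbf{#1}}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\ch}{ch}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}
\title{Closed symplectic manifolds up to stable diffeomorphism}
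\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the stable form of the existence problem for symplectic structures. A closed oriented manifold of dimension $2n\geq 6$ is stably diffeomorphic to a symplectic manifold if and only if it is stably complex and has a class $a\in H^2$ with $a^n>0$. If the fundamental group is polycyclic-by-finite, such a manifold becomes symplectic after connected sum with copies of $S^n\times S^n$.

The proof uses modified surgery to fill prequantization bundles away from finitely many overtwisted singular points. These points are then removed by adding genus along symplectic hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic problem of symplectic topology is to decide which closed oriented manifolds $X$ of dimension $2n$ carry a symplectic form. Such a manifold must be almost complex, and it must have a class $a\in H^2(X;\R)$ with $a^n>0$. Thurston \cite{Th} conjectured that these conditions suffice. In dimension four Taubes \cite{Ta} showed that they do not. In higher dimensions the conjecture is open; see \cite[Conjecture 6.1]{El15}, \cite{Sa} and, for a recent approach, \cite{Gh}.

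The known general constructions control only a small part of the topology. Gompf \cite{Go95} realized every finitely presented group as the fundamental group of a closed symplectic manifold. Eliashberg and Murphy \cite{EM} showed that for $2n\geq6$ the connected sum of an almost complex manifold and a symplectic one carries a symplectic form with one conical singularity. For non-singular forms there is the following result of Fine and Panov.

\begin{Theorem}[\cite{FP}]
Every closed oriented manifold of even dimension receives a map of positive degree from a closed symplectic manifold. \qed
\end{Theorem}

Two $2n$-manifolds are \emph{stably diffeomorphic} if they become diffeomorphic after taking the connected sum of each with some copies of $S^n\times S^n$. Stabilization preserves the fundamental group, the signature and the Pontrjagin classes, and it changes the cohomology only by a hyperbolic form in the middle degree. We determine which stable diffeomorphism classes contain a symplectic manifold.

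\begin{Theorem}\label{thm:stable}
A closed connected oriented manifold $X$ of dimension $2n\geq6$ is stably diffeomorphic to a symplectic manifold if and only if it admits a stable complex structure and a class $a\in H^2(X;\R)$ with $a^n>0$.
\end{Theorem}

For many fundamental groups it is enough to stabilize $X$ alone.

\begin{Corollary}\label{cor:sum}
Suppose that $X$ satisfies the conditions of Theorem \ref{thm:stable} and that $\pi_1(X)$ is polycyclic-by-finite. Then $X\#g(S^n\times S^n)$ is symplectic for infinitely many $g$.
\end{Corollary}

The corollary applies to $\C\PP^n\#\C\PP^n$, to every homotopy $\C\PP^3$, and to $T^{2n}\#\Sigma$ for every homotopy sphere $\Sigma$. It has no analogue in dimension four, where $\C\PP^2\#\C\PP^2\#g(S^2\times S^2)$ is never symplectic \cite{Ta}. Both results come from the following statement, which also prescribes the symplectic class.

\begin{Theorem}\label{thm:main}
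Let $X$ be a closed connected stably complex manifold of dimension $2n\geq4$, and let $a\in H^2(X;\Q)$ satisfy $a^n>0$. Then there are a closed symplectic manifold $(N,\omega)$ and an $n$-connected degree one normal map $f\colon N\to X$, normally bordant to the identity, with $[\omega]=f^*a$.
\end{Theorem}

\begin{Remark}
We do not prove that $X$ itself is symplectic, and we have no bound for $g$. We also do not prescribe the almost complex structure: the construction gives $c_1(N)=f^*(c_1(X)-Ka)$ with $K$ large.
\end{Remark}

Our starting point is the method of Bowden, Crowley and Stipsicz \cite{BCS1,BCS2}. They observed that surgery below the middle dimension turns a stably complex bordism over a suitable space into a cobordism to which Eliashberg's $h$-principle applies. (Lazarev \cite{La} later proved versions of their results for contact structures.) We apply this observation to the circle bundle over a symplectic divisor $D$, which is available by induction on the dimension. The outcome is a closed manifold containing $D$ that is symplectic except at finitely many overtwisted singular points, as in \cite{CMP,EM}.

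Two further steps are needed. First, the monodromy of each singular point is a product of commutators, so the point can be removed once it is connected to a surface of positive genus. We create this genus by a degree one modification along a symplectic hypersurface. The modification is a relative of Gompf's sum with an elliptic surface \cite{Go95}, and its normal invariant is of the kind studied by Meyerhoff and Petrie \cite{MP}. Second, adding genus changes the Pontrjagin classes, and always in the same direction. We cancel the change by showing that the cost of removing $t$ singular points can be made to grow more slowly than $t$.

\medskip
{\bf Outline of the paper:} Section \ref{sec:flags} sets up the bordism groups and a product for symplectic manifolds with a flag of divisors. Section \ref{sec:genus} describes how to add genus. In Section \ref{sec:defects} we construct and remove the singular points, and in Section \ref{sec:step} we deduce the inductive step. Section \ref{sec:models} shows that the changes in the Pontrjagin classes can be reversed. The results above are proved in Section \ref{sec:proofs}.

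\section{Flags and surgery}\label{sec:flags}

We write $\PP^n=\C\PP^n$ and $S^1=\R/\Z$, and we smooth corners without comment. A space has \emph{homotopy dimension at most $k$} if it is homotopy equivalent to a $k$-dimensional complex. Until Section \ref{sec:proofs}, $X$ is a finite connected complex with a complex line bundle $L$, and $a=c_1(L)$. Pull-backs of $L$ are again denoted by $L$.

\subsection{Bordism groups}
Let $\eta$ be a stable complex vector bundle over $X$. An \emph{$(X,\eta)$-structure} on a manifold $M$ is a map $f\colon M\to X$ together with a stable isomorphism $TM\cong f^*\eta$. Wherever $M$ is symplectic or contact, we require this isomorphism to be complex. The bordism groups are denoted by $\Omega_k(X;\eta)$; they are the tangential version of the groups in \cite{BCS1}. Passing to the zero set of a transverse section of $L$ defines a homomorphism
\[ \Sm\colon\Omega_k(X;\eta)\to\Omega_{k-2}(X;\eta-L). \]

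An element $\nu\in[X,G/U]$ is represented by a fibre-preserving map $\cE_1\to\cE_2$ of complex vector bundles which is non-zero outside a compact set and has degree one on each fibre. Pull this map back to $M$, make it transverse to zero and take its zero set. This gives a class
\[ \nu\cdot[M]\in\Omega_k(X;\eta+\cE_1-\cE_2). \]
The action is additive in $\nu$, and it commutes with $\Sm$ because both composites are represented by the common zero set. By the Pontrjagin--Thom construction, every degree one class over a closed stably complex manifold $X$ has the form $\nu\cdot[X]$. Its normal bordism class is determined by the image of $\nu$ in $[X,G/O]$. Elements of $[\PP^n,G/U]$ act through the classifying map of $L$.

We shall check connectivity with the following lemma.

\begin{Lemma}\label{lem:conn}
Let $g\colon A'\to A$ be a proper surjection of connected manifolds whose fibres are connected polyhedra. Then $g$ is onto on $\pi_1$, and the kernel is normally generated by loops in the fibres. Suppose that this kernel is trivial and that, for all local coefficients, $g^*$ is bijective in degrees below $n$ and injective in degree $n$. Then $g$ is $n$-connected.
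\end{Lemma}

\begin{proof}
A covering of $A'$ which is trivial over each fibre is trivial near each fibre, and so descends to $A$. This gives the first claim. The second is the relative Hurewicz theorem.
\end{proof}

\subsection{Positive maps}
For a complex-valued covector $\varphi$ on a symplectic vector space of dimension $2n$, define $\an\varphi\in\R$ by
\[ n\,\mathrm{Re}\,\varphi\wedge\mathrm{Im}\,\varphi\wedge\omega^{n-1}=\an\varphi\,\omega^n. \]
This is a Hermitian form of signature $(n,n)$. Its maximal positive subspaces are the spaces of $(1,0)$-forms of the tame complex structures. So for a real linear map $\ell$ to a complex vector space the following are equivalent:
\begin{itemize}
\item $\ell$ is complex linear for some tame complex structure;
\item $\an{\varphi\circ\ell}>0$ for every complex linear functional $\varphi$ with $\varphi\circ\ell\neq0$.
\end{itemize}
We call such a map \emph{positive}; compare \cite{Go05}. The kernel of a positive surjection is symplectic, and in families its symplectic complement is isomorphic to the target as a complex bundle. If $(\ell_1,\ell_2)$ is a positive surjection, then so is $\ell_2|_{\ker\ell_1}$.

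A map from a symplectic manifold to a complex manifold is \emph{positive} if its derivative is positive at each point. A finite set of sections of line bundles is a \emph{positive system} if at each point the derivatives of the members vanishing there form a positive surjection. A \emph{positive section} is a positive system with one member.

\subsection{Flagged manifolds}

\begin{Definition}
A closed symplectic manifold $(N^{2n},\omega)$ with an $(X,\eta)$-structure and $[\omega]=f^*a$ is \defin{flagged} if it has symplectic submanifolds $N=N_n\supset\dots\supset N_0$ such that $N_{i-1}$ is the zero set of a positive section of $L|_{N_i}$ and each $f|_{N_i}$ is $i$-connected. It is a \defin{model} if $(X,L)=(\PP^n,\mathcal O(1))$, $N_0$ is a point, and $N_i\setminus N_{i-1}$ is simply connected for $i\geq2$.
\end{Definition}

A model $Q$ has degree one over $\PP^n$, so it has a class $\nu(Q)\in[\PP^n,G/U]$.

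Let $W_i$ be the complement in $N_i$ of an open tubular neighbourhood of $N_{i-1}$. The pair $(N_i,N_{i-1})$ is $(i-1)$-connected. By duality $H^k(W_i)=0$ for $k>i$, with any coefficients pulled back from $X$. For a model and $i\geq1$, the Gysin sequence shows in addition that the reduced cohomology of $W_i$ is free and concentrated in degree $i$.

Put $H_i=\{z_0=\dots=z_{i-1}=0\}\subset\PP^n$. We call the point $H_n$ the \emph{vertex}.

\begin{Lemma}\label{lem:collapse}
Let $N$ be flagged. After an isotopy of the flag and of its sections, there are a positive map $c=[z_0:\dots:z_n]\colon N\to\PP^n$ and an isomorphism $c^*\mathcal O(1)\cong L$ with the following properties.
\begin{enumerate}
\item We have $N_i=\{z_{i+1}=\dots=z_n=0\}$, and $z_i|_{N_i}$ is the given section. There is a compatible $J$ such that, for all $i$, the derivatives of $z_{i+1},\dots,z_n$ are complex linear along $N_i$.
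\item Over $H_i\setminus H_{i+1}$ the map $c$ is a smooth fibre bundle with fibre $W_i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $c'\colon N_{n-1}\to\PP^{n-1}$ has been constructed, and let $\mathrm{pr}$ be the projection from the vertex. The total space of $L|_{N_{n-1}}$ is
\[ \{(p,y)\in N_{n-1}\times(\PP^n\setminus H_n): c'(p)=\mathrm{pr}(y)\}. \]
Each of its tangent spaces is complex for a product of tame complex structures, so $\frac12(\omega+\omega_{FS})$ is symplectic on it. On the zero section this form is $\frac12(\omega+c'^*\omega_{FS})$, which is joined to $\omega$ by a segment of cohomologous symplectic forms. Moser's theorem and the symplectic neighbourhood theorem therefore identify a neighbourhood of the zero section with a neighbourhood of $N_{n-1}$ in $N$.

Let $r\colon\PP^n\to\PP^n$ be a smooth radial map which is the identity near $\PP^{n-1}$, collapses a very large closed ball to the vertex, and is a diffeomorphism elsewhere. Put $c(p,y)=r(y)$, and send the rest of $N$ to the vertex. Outside the ball, the complex structure pulled back by $r$ is tamed by $\omega_{FS}$ and makes $\mathrm{pr}$ holomorphic. Hence $c$ is positive. Both properties follow by induction, with $J$ chosen along $N_{n-1}$ as the sum of the previous $J$ and the complex structure of $L$.
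\end{proof}

We call $c$ a \emph{collapse map}. Suppose that a map to $\PP^n$ is a smooth fibre bundle over each stratum of an algebraic stratification. By a \emph{linear section} we mean the preimage of a linear subspace transverse to the strata. Such subspaces form a Zariski open set, so all linear sections of one dimension are isotopic.

\begin{Lemma}\label{lem:product}
Let $N$ be flagged and let $Q^1,\dots,Q^t$ be models of the same dimension. Compose their collapse maps with projective transformations which put the flags $H_\bullet$ in general position. Then the fibre product $N*Q^1*\dots*Q^t$ over $\PP^n$, with the average of the symplectic forms, maps positively to $\PP^n$ and is flagged by linear sections. It is obtained from $N$ by the action of $\sum\nu(Q^j)$, and it is a model if $N$ is.
\end{Lemma}

\begin{proof}
The fibre product is transverse, and its tangent spaces are complex for products of tame structures. This gives the symplectic statements and the complex bundle data. The statement about $\nu$ follows from the definition of the action.

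For connectivity we add one factor $Q$ at a time. Let $A$ be a generic linear section of complex dimension $i\geq1$ of the previous product, and let $g\colon A'\to A$ be its preimage in the new one. Let $A_r\subset A$ be the part over the subspace $H_r$ belonging to $Q$. This is a linear section of dimension $i-r$, so $(A_r,A_{r+1})$ is $(i-r-1)$-connected. The fibre of $g$ over $A_r\setminus A_{r+1}$ is the piece $W_r$ of $Q$. For $r\geq1$ the Leray spectral sequence of $g$ thus has
\[ E_2^{p,r}=H^p\bigl(A_r,A_{r+1};H^r(W_r)\otimes\cL\bigr)=0\qquad\text{for }p+r<i, \]
where $\cL$ is any local system on $A$. If $i\geq2$, a loop in a fibre $W_1$ can be moved along $A_1$ into a neighbourhood of a fibre $W_2$, where it is contractible. By Lemma \ref{lem:conn}, $g$ is $i$-connected. The argument about loops also works in the complement of a further hyperplane, which gives the last claim.
\end{proof}

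The next lemma is the form of the Lefschetz theorem that we need.

\begin{Lemma}\label{lem:artin}
Let $A$ be an affine variety of dimension $m$ and let $\Theta\subset A$ be finite. Let $c\colon A'\to A$ be a proper map of polyhedra which is a fibre bundle over the strata of an algebraic stratification. Suppose that for every local system in a given class, closed under $\mathrm{Hom}(-,\Q/\Z)$, the fibres over strata of codimension $r$ in $A\setminus\Theta$ have no cohomology above degree $r$. Then $H_k(A',c^{-1}(\Theta))=0$ for $k>m$ with these coefficients.
\end{Lemma}

\begin{proof}
It suffices to treat cohomology. In the Leray spectral sequence of the pair, the $r$th direct image is weakly constructible and its support has dimension at most $m-r$. By Artin's vanishing theorem \cite[Theorem 10.3.8]{KS}, such a sheaf on an affine variety has no cohomology above degree $m-r$.
\end{proof}

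\section{Adding genus along a hypersurface}\label{sec:genus}

We replace the normal discs of a hypersurface by Milnor fibres of a cusp. Fix an odd integer $q\geq9$. Let $S^1$ act on $\C^2$ with weights $(2,q)$, so that $\gamma(v)=v_1^q-v_2^2$ has weight $2q$. Let $\BB$ be the closed unit ball, and let $\chi$ be an invariant cut-off function which is supported in its interior and equals $1$ near $0$.

Choose a smooth function $\theta\colon\C^2\to\C$ of weight one which vanishes on $\BB$ and maps $\gamma^{-1}(0)\setminus\BB$ diffeomorphically onto $\C^*$. We also require that $d\theta$ vanish on the normal spaces of this curve. The map $(\theta,\gamma)$ has degree one, because a point $(t,0)$ with $t\neq0$ has exactly one preimage. For each $d\geq1$ it defines a class
\[ \pi_d=\bigl[L^{2d}\oplus L^{qd}\to L^d\oplus L^{2qd}\bigr]\in[X,G/U]. \]

Let $(M^{2n},\omega)$ be a closed symplectic $(X,\eta)$-manifold, and let $(s,b)$ be a positive system of sections of $L^d$ and $L^{2qd}$. Put $S=s^{-1}(0)$ and $Z=S\cap b^{-1}(0)$. For small $\epsilon>0$ define
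\[ M'=\bigl\{(p,v)\in L^{2d}\oplus L^{qd}:\ \theta(v)=s(p),\ \gamma(v)=\epsilon\chi(v)b(p)\bigr\}. \]
The projection $M'\to M$ is a diffeomorphism over $M\setminus S$, and its fibres over $Z$ are contractible. Its fibres over $S\setminus Z$ are surfaces of genus $(q-1)/2$ with one boundary circle. Their first cohomology groups form a local system $\cH$. We call $(S,Z)$ a \emph{Lefschetz pair} if
\[ H_k(S\setminus Z;\cL)=H_k(S\setminus Z;\cH\otimes\cL)=0\qquad\text{for }k>n-1 \]
and all local systems $\cL$ on $M$.

Choose a unitary connection on $L^d$. Let $\beta$ be the $1$-form on $L^{2d}\oplus L^{qd}$ which vanishes on the horizontal spaces and is the standard Liouville form on the fibres.

\begin{Proposition}\label{prop:genus}
For small $\kappa>0$ the form $\omega+\kappa\,d\beta$ is symplectic on $M'$, and $M'$ represents $\pi_d\cdot[M]$. If $(s,b)$ is part of a larger positive system, then the other members pull back to a positive system on $M'$.

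If $(S,Z)$ is a Lefschetz pair, then $M'\to M$ is $n$-connected. For $n\geq2$ it is then also an isomorphism on $\pi_1$ over the complement of the zero set of any other member.
\end{Proposition}

\begin{proof}
The horizontal and vertical spaces are symplectically orthogonal. On compact sets we therefore have
\[ \an\varphi=\an{\varphi_{\rm hor}}+O(\kappa)+\kappa^{-1}\an{\varphi_{\rm vert}}, \]
where the brackets on the right refer to $\omega$ and to the standard form. At a point of $M'$, let $\varphi$ be a non-trivial complex combination of the derivatives of $\theta-s$, of $\gamma-\epsilon\chi b$ and of the other members vanishing there.

Outside $\BB$ the pair $(d\theta,d\gamma)$ is a positive isomorphism. On $\BB$ we have $s=0$ and $d\theta=0$. There the vertical derivative of $\gamma-\epsilon\chi b$ is a positive surjection except at $v=0$, where $b=0$. Thus $\an{\varphi_{\rm vert}}\geq0$. In the case of equality, $\varphi_{\rm hor}$ is a non-trivial combination of derivatives of members which vanish at $p$, so $\an{\varphi_{\rm hor}}>0$. By compactness $\an\varphi>0$ for small $\kappa$. This proves the first paragraph, including the fact that the bundle data are complex.

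In the Leray spectral sequence of $M'\to M$, the only terms with $r>0$ are $E_2^{p,1}=H_c^p(S\setminus Z;\cH\otimes\cL)$. By duality they vanish for $p<n-1$. If $n\geq2$, then $S\setminus Z$ has no closed component. Every loop in a fibre can therefore be moved along $S$ to $Z$ and contracted there, avoiding the zeros of any other member. Now apply Lemma \ref{lem:conn}.
\end{proof}

We are free to change the connection, and to change $s$ and $b$ without moving their zeros. Over a contractible region on which $b\neq0$ we always take $b=1$ and the trivial connection. If the region misses $S$ we also take $s$ constant, and then the symplectic form is unchanged there. If the region is a product with a disc and $s$ is the coordinate on the disc, the construction only adds genus to that disc.

\section{Defects}\label{sec:defects}

In this section $n=m+1\geq2$.

\subsection{The local model}\label{subsec:local}
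Let $(F^{2m},\lambda)$ be the $E_8$-plumbing of cotangent disc bundles of $S^m$. Its core $\Lambda$ is a union of Lagrangian spheres $\Lambda_1,\dots,\Lambda_8$ on which $\lambda$ restricts to zero. We number them so that $\Lambda_{2i-1}$ meets $\Lambda_{2i}$. For every $m$ the intersection form of $F$ is unimodular and $\del F$ is connected.

Let $E\to\DD$ be the Lefschetz fibration with fibre $F$ and vanishing cycles $\Lambda_i$. Let $\DD^\circ$ be the complement of small discs about the critical values. Over $\DD^\circ$ we take the fibration to be flat, with holonomy generated by the Dehn twists $\tau_i$. The total space is a ball, and we fix a complex trivialization of $TE$.

Let $\Sigma$ be a framed surface with an area form, and let $g\colon\Sigma\to\DD$ be transverse to the critical values. The pull-back $E_g\subset\Sigma\times E$ is a manifold, stably framed by $TE_g\oplus\C\cong T\Sigma\oplus TE$. Over $g^{-1}(\DD^\circ)$ and near the horizontal boundary it carries the locally split symplectic form $d\lambda+\omega_\Sigma$, and there the framing is complex. This form has primitives $\tilde\lambda+\lambda_\Sigma$, where in flat trivializations $\tilde\lambda-\lambda$ is the differential of a function vanishing near $\del F$. Such forms $\tilde\lambda$ can be constructed, and extended from closed subsets of the base, using partitions of unity.

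Put $\beta_i=\tau_{2i-1}\tau_{2i}$. By the braid relation, $\beta_i(\Lambda_{2i-1})$ is isotopic to $\Lambda_{2i}$, and
\[ \phi=\prod_{i=1}^4[\tau_{2i-1},\beta_i]\ \simeq\ \prod_{i=1}^4\tau_{2i-1}\tau_{2i}^{-1}. \]
The corresponding product of commutators in $\pi_1(\DD^\circ)$ bounds a disc $g\colon\Delta\to\DD$ which meets the critical values four times positively and four times negatively. Put $R_0=E_g$. Its eight vanishing cycles cancel the eight $m$-handles of $F\times\Delta$, so $R_0$ is a ball. Its boundary $Y_0$ is the contact open book with page $F$ and monodromy $\phi$. We may take $\Lambda_8$ to be a leaf of the $E_8$ tree. Then this open book is a negative stabilization, and so $Y_0$ is overtwisted \cite{CMP}.

The \emph{core} of $R_0$ is the part over a smaller disc, with a collar of the horizontal boundary removed. The split form is defined outside the core.

\begin{Definition}
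A \defin{manifold with defects} is a closed $(X,\eta)$-manifold with a closed $2$-form and finitely many disjoint copies of $R_0$, called defects. The form is symplectic outside their cores. On each defect it is the split form outside the core, for some area form on $\Delta$ and some rescaling of $\lambda$. The $(X,\eta)$-structure on a defect is given by a constant map and the framing.

A defect is \defin{tied} to a symplectic hypersurface $S$ if $S\cap R_0$ is a single fibre $F$ lying outside the core.
\end{Definition}

The constructions of Section \ref{sec:flags} apply without change to manifolds whose defects lie in $W_n$.

\subsection{Removing tied defects}

\begin{Proposition}\label{prop:remove}
Let $M$ have defects and satisfy $[\omega]=f^*a$. Let $(s,b)$ be a positive system defining a Lefschetz pair. Suppose that $b$ has no zeros on the defects, and that each defect is either tied to $S$ or disjoint from it. Then $M'$ can be changed over the tied defects into a manifold $N$ in which only the other defects remain. It represents $\pi_d\cdot[M]$ and satisfies $[\omega]=f^*a$.

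If $M\to X$ is $n$-connected, then so is $N\to X$. If another member of the positive system has no zeros on the defects, then the fundamental group of the complement of its zero set is unchanged.
\end{Proposition}

\begin{proof}
Consider one tied defect; the others are treated simultaneously. Since $R_0$ is contractible, we may assume that $s$ is a coordinate on $\Delta$ there. The preimage of $R_0$ in $M'$ is then $R=E_{g_0}$, where $g_0$ is the composite $\Sigma\to\Delta\to\DD$ and $\Sigma$ has genus $(q-1)/2\geq4$.

The loop $g_0|_{\del\Sigma}$ is a product of four commutators, so it extends to a map $g_1\colon\Sigma\to\DD^\circ$. Define $N$ by replacing $R$ with the symplectic manifold $R'=E_{g_1}$. A generic homotopy from $g_0$ to $g_1$ in $\DD$, fixed on $\del\Sigma$, gives a framed bordism from $R$ to $R'$ relative to the boundary. Hence $[N]=[M']$.

Represent $f^*a$ by a form vanishing on $R$, and choose a primitive of its difference from the $2$-form of $M'$. As $H^1(R)=H^1(\Sigma)$, we can arrange that this primitive has the shape $\tilde\lambda+\lambda_\Sigma$ near $\del R$. It then extends over $R'$, so $[\omega]=f^*a$ on $N$.

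Put $A=M'\setminus\mathrm{int}\,R$. Both $R$ and $R'$ are built from handles of index at most $n$, so $(M',A)$ and $(N,A)$ are $(n-1)$-connected. For $n\geq3$ it follows that $A$, $M'$ and $N$ have the same fundamental group.

For $n=2$, take $x\in\del F$. Since $\del F$ is connected, $x$ is joined to $Z$ by an arc in $S$ which avoids the interiors of the defects. Along this arc the loops in $\{x\}\times\Sigma$ contract in $A$. The quotient of $\pi_1(\del R)$ by these loops is $\pi_1(Y_0)=1$. So $\pi_1(\del R)\to\pi_1(A)$ is trivial, and van Kampen's theorem gives the same conclusion. Both arguments also work in the complement of the further zero set.

Now suppose that $M\to X$ is $n$-connected. By Proposition \ref{prop:genus} so is $M'\to X$. With coefficients in $\Z[\pi_1X]$, the map
\[ H_n(R,\del R)=H_n(M',A)\longrightarrow H_n(X,A) \]
is therefore onto. The integral intersection form on $H_n(R)=H_m(F)\otimes H_1(\Sigma)$ is unimodular, so $H_n(R)\to H_n(R,\del R)$ is onto as well. But $f$ is constant on $R$, and so $H_n(X,A)=0$. Thus $A\to X$ is $n$-connected, and hence so is $N\to X$.
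\end{proof}

\subsection{Weinstein cobordisms from bordism classes}
We use the following form of the $h$-principle for Weinstein cobordisms.

\begin{Theorem}[\cite{CE,El89,BEM}]\label{thm:h}
Let $V$ be a connected cobordism of dimension $2n\geq4$ between non-empty contact manifolds, all of whose components are overtwisted. Suppose that $V$ is built on $\del_-V$ from handles of index at most $n$. Then every almost complex structure on $V$ inducing the given contact structures is homotopic, relative to the boundary, to that of a Weinstein cobordism. \qed
\end{Theorem}

Indeed, the handles can be attached away from an overtwisted disc by \cite[Theorems 13.1 and 13.2]{CE}. The parametric $h$-principle for overtwisted structures, in the form recalled in \cite[Section 1]{EM}, then identifies the outgoing contact structure with the given one.

For the rest of this section let $x\in\Omega_{2n}(X;\eta)$, and suppose that $\Sm(x)$ is represented by a flagged manifold $D^{2m}$. Let $(Y,\alpha)$ be the circle bundle of $L|_D$, with $d\alpha=\omega_D$. Let $SL\to X$ be the circle bundle of $L$. The map $Y\to SL$ is $m$-connected. The next proposition is where we use the method of \cite{BCS1,BCS2}.

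\begin{Proposition}\label{prop:weinstein}
There is a Weinstein cobordism $V$ from a disjoint union of copies of $Y_0$ to $Y$, with an $(SL,\eta)$-structure extending those on its boundary, such that $V\to SL$ is $n$-connected. The union $M$ of $V$, the balls $R_0$ and the disc bundle of $L|_D$ represents $x$, and $M\to X$ is $n$-connected.
\end{Proposition}

\begin{proof}
Take a representative of $x$ and a bordism from its divisor to $D$. Attaching the disc bundle of $L$ over this bordism gives a representative which is the union of the disc bundle over $D$ and an $(SL,\eta)$-null-bordism of $Y$.

Attach eight Weinstein handles to $Y_0$ along vanishing cycles of $E$, so as to change each $\tau_{2i}^{-1}$ in $\phi$ into $\tau_{2i}$. This gives a cobordism to the standard contact sphere. It is stably trivial as a complex bundle, because the framing extends over the same handles in $E$. Summing with $Y\times[0,1]$ gives a Weinstein cobordism $V_1$ from the overtwisted manifold $Y^-=Y\#Y_0$ to $Y$. The $(SL,\eta)$-structure of $Y$ extends over $V_1$, and $Y^-\to SL$ is $m$-connected.

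Glue $-V_1$ to the null-bordism of $Y$ to get a null-bordism $U$ of $Y^-$. By surgery below the middle dimension \cite{Kr,BCS1} we make $U\to SL$ $n$-connected. Then $(U,Y^-)$ is $m$-connected. For $n\geq3$, Wall's theorem \cite{Wa} gives a decomposition of $U$ with handles of index at most $n$. For $n=2$, the core of each $1$-handle relative to $Y^-$ can be completed in $Y^-$ to a null-homotopic circle. Surgery on these circles replaces the $1$-handles by $2$-handles and gives the same conclusion.

It remains to destabilize the complex structure. Consider a connected stably complex $2n$-manifold with contact boundary. Its stable complex bundle has a representative of rank $n$ extending the one on the boundary. Let $e$ be the Euler number of this representative relative to the Liouville field. The only obstruction to destabilizing lies in $\pi_{2n}(SO/SO(2n))=\Z$, and up to sign it equals
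\[ o=(-1)^n(e-\chi)/2, \]
where $\chi$ is the Euler characteristic. The number $o$ is additive, and connected sum with a framed null-bordant $S^n\times S^n$ lowers it by one.

Let $R$ and $R'$ be as in the proof of Proposition \ref{prop:remove}. They are framed and have the same boundary, so $e(R)=e(R')=\chi(R')$. Moreover $\chi(R)=\chi(R')+8(-1)^n$. Hence $o(R_0)=o(R)=-4$, and deleting a ball framed as $R_0$ from $U$ raises $o$ by $4$.

Delete at least one such ball, and enough of them to make $o\geq0$. Then add $o$ copies of $S^n\times S^n$. Theorem \ref{thm:h} applies to the result, and we obtain $V$ by gluing $V_1$ on top. None of these steps changes the class $x$.

Finally, $(M,D)$ is $m$-connected. The map $\pi_n(M,D)\to\pi_n(X,D)$ is onto, because $\pi_n(V,Y)\to\pi_n(SL,Y)\cong\pi_n(X,D)$ is onto. So $M\to X$ is $n$-connected.
\end{proof}

\subsection{Tying the defects}
We now fill in a hypersurface near the vertex so that it passes through all the defects. The construction is related to the symplectic hats of \cite{EG}.

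\begin{Proposition}\label{prop:tie}
The manifold $M$ can be made into a flagged manifold with defects. It has a collapse map $c$, with the defects in $W=c^{-1}(H_n)$, for which there is an integer $l$ with the following property.

Let $G$ be a holomorphic function near the vertex. Suppose that its leading term has degree $l$ and defines a smooth hypersurface in $\PP^m$ transverse to the strata. Then near $W$ the hypersurface $\{G\circ c=0\}\setminus W$ extends over $W$ as the zero set of a positive section. All defects are tied to it, and its part $S_0$ in $W$ satisfies $H_j(S_0)=0$ for $j>m$, with any coefficients pulled back from $X$.
\end{Proposition}

If $D=\PP^m$, we use the identity in place of the collapse map of $D$. Then $c$ is a diffeomorphism outside $W$, and the leading term of $G$ only has to be smooth.

\begin{proof}
Let $[z_0:\dots:z_m]$ be the collapse map of $D$. We regard sections of $L^k$ as functions of weight $k$ on $Y$.

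\smallskip\noindent\emph{Step 1: the position of $\Lambda$ in $Y$.}
Each component of $\del_-V$ contains a copy of $\Lambda$ in a page. We write $\Lambda$ and $F$ also for the unions of these copies. The points of $\del_-V$ whose Liouville trajectories do not reach $Y$ form a compact union of finitely many submanifolds of dimension at most $m$. After a small contact isotopy $\Lambda$ avoids them. The flow then gives a contact embedding $\iota$ into $Y$ of a neighbourhood of $\Lambda\times0$ in $(F\times\R,\lambda+dz)$. By contact isotopies of $Y$ we arrange the following.
\begin{enumerate}
\item[(a)] The projection of $\Lambda$ to $D$ has only transverse double points, and none of them lies on $D_{m-1}$.
\item[(b)] Over each double point the two branches differ by a rational rotation.
\item[(c)] Near $\Lambda$ we have $\iota^*\alpha=\lambda+dz$.
\end{enumerate}
Condition (a) is generic. For (b), translate one branch slightly along the Reeb flow near each double point that is not a node of $\Lambda$.

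For (c), join the two contact forms by $\alpha_t=e^{tw}\alpha_0$, with Reeb fields $\mathsf R_t$. A partition of unity gives a smooth family of hypersurfaces containing $\Lambda$ and transverse to $\mathsf R_t$. Solve $\mathsf R_tK_t=-w$ with $K_t=0$ on these hypersurfaces. The contact isotopy generated by $K_t$ preserves $\Lambda$ and pulls $\alpha_t$ back to $\alpha_0$ near $\Lambda$.

\smallskip\noindent\emph{Step 2: a Donaldson section.}
We adapt the construction of \cite{AGM}. At the double points choose Darboux charts in which the branches are $\R^m$ and $i\R^m$. Choose $J$ as in Lemma \ref{lem:collapse} and standard in these charts. Each sphere $\Lambda_i$ has an immersed cotangent neighbourhood in $D$ which is linear in the charts and has fibres tangent to $JT\Lambda_i$. Over it $\alpha=dz+p\,dy$, with $z=0$ on $\Lambda_i$.

The section $\sigma=\exp(-\pi|p|^2+2\pi iz)$ satisfies $\bar\del\sigma/\sigma=O(|p|^2)$. Its powers $\sigma^k$, multiplied by a fixed cut-off function, are therefore asymptotically holomorphic. Push them forward to $D$ and sum over the spheres. Near a double point each branch is a cotangent fibre of the other. So by (b) the sum is real and at least $1$ on $\Lambda$ whenever $k$ is sufficiently divisible.

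By \cite{Do,Au,Mo}, an asymptotically holomorphic sequence has an arbitrarily small asymptotically holomorphic perturbation whose restrictions to finitely many given $J$-complex submanifolds are uniformly transverse to zero. For large $k$ the complement of its zero set in such a submanifold of complex dimension $i$ has homotopy dimension at most $i$, and the inclusion of the zero set is $(i-1)$-connected.

Apply this to the flag of $D$. We obtain a section $s_1$ of $L^k$, with zero set $B$, such that
\begin{equation}\label{eq:don}
|\bar\del s_1|<\bigl|\del s_1|_{TD_i}\bigr|\qquad\text{along }B\cap D_i .
\end{equation}
The manifold $B$ is flagged by its intersections with the $D_i$. The real part of $s_1$ is positive on $\Lambda$. After multiplying by a nowhere zero function on $D$, we may thus assume that $s_1=-1$ on $\Lambda$ and $|s_1|=1$ nearby.

\smallskip\noindent\emph{Step 3: an algebraic section.}
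Put $l=k+1$ and $s_2=\sum_i\eps^{m-i}z_i^l$, with zero set $B'$. We claim that $(s_1,s_2)$ is a positive system for small $\eps$.

Let $\eps\to0$, and consider points of $B'$ converging to a point of $D_i\setminus D_{i-1}$. In the trivialization $z_i=1$ the equation of $B'$ is
\[ \sum_{r>i}\eps^{i-r}z_r^l+1+O(\eps)=0. \]
For some $r>i$ the term $\eps^{i-r}z_r^l$ stays away from zero along a subsequence, and so $|\eps^{i-r}z_r^{l-1}|\to\infty$. After normalization, $\nabla s_2$ therefore subconverges to a non-zero combination $\varphi$ of $\nabla z_{i+1},\dots,\nabla z_m$. This covector is $J$-linear and vanishes on $TD_i$. If the limit point lies on $B$, then \eqref{eq:don} shows that $(\nabla s_1,\varphi)$ is a positive surjection. Positive surjections form an open set, and the claim follows.

With coefficients from $X$ we have
\begin{equation}\label{eq:van}
H^j_c(D\setminus B')=0\quad\text{and}\quad H_c^{j-1}(B\setminus B')=0\qquad\text{for }j<m.
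\end{equation}
The first statement follows from Lemma \ref{lem:artin} and duality. For the second, restrict to $B$ and scale $z_0$ to zero. Then deform $z_1,\dots,z_m$ to the components of a collapse map of $B$, through sections which cut out the flag of $B$ in the same way. The limit argument above shows that $s_2|_B$ stays transverse to zero if $\eps$ is small. So $B\cap B'$ is isotopic to the preimage of a Fermat hypersurface under the collapse map of $B$, and Lemma \ref{lem:artin} applies again.

\smallskip\noindent\emph{Step 4: a hypersurface in the symplectization.}
Let $(\sigma_0,\sigma_1)$ be a positive system on $D$ with weights $k_0<k_1$. On $(0,1)\times Y$, with the form $d(u\alpha)$, consider
\[ s=(1-\rho(u))\sigma_0+\rho(u)\sigma_1, \]
where $\rho$ increases from $0$ to $1$ within a given interval. At a zero of $s$ we have $\sigma_0=-\rho v$ and $\sigma_1=(1-\rho)v$, with $v=\sigma_1-\sigma_0$. The derivatives of $s$ along $\del_u$ and the Reeb field are $\rho'v$ and $2\pi i(k_1-k_0)\rho(1-\rho)v$. Hence
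\[ \an{ds}=u^{-1}\an{(1-\rho)\nabla\sigma_0+\rho\nabla\sigma_1}+2\pi(k_1-k_0)\,\rho'\rho(1-\rho)|v|^2. \]
The first term is bounded, and it is positive wherever $\rho(1-\rho)v=0$. So $s$ is positive provided that $\rho'$ is large except where $\rho$ is close to $0$ or $1$.

Apply this to $(1,s_1)$ on $[\frac14,\frac12]$ and to $(s_1,s_2)$ on $[\frac12,\frac34]$. We obtain a positive section $s$ which equals $1$ for $u\leq\frac14$ and $s_2$ for $u\geq\frac34$. Its zero set meets $(0,1)\times\Lambda$ only at the level $u_0$ where the first function $\rho$ equals $\frac12$. Near this intersection it has the form $\{u=u_0,\ z=\zeta(y)\}$, where $y\in F$ and $\zeta|_\Lambda=0$. The flow of a cut-off of the Hamiltonian $\pm(u-u_0)\zeta$ preserves $(0,1)\times\Lambda$. Using it, we arrange that the zero set is $\{u=u_0,\ z=0\}$ near the intersection.

\smallskip\noindent\emph{Step 5: assembling $M$.}
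Complete the fibres of $R_0$, and extend $g$ radially to the plane so that it is constant on a sector. Use polar coordinates $(u,z)$ with area form $du\wedge dz$. The form $\tilde\lambda+u\,dz$ identifies the complement of a compact set with the positive half of the symplectization of $Y_0$. Over the sector we take it to be $\lambda+u\,dz$.

Glue on $V$ far out along these ends, and then the positive half of the symplectization of $Y$. For small $\delta$ the Liouville flow gives an embedding of $F\times\{u\geq1,\ |z|\leq\delta\}$ which preserves the Liouville forms. By (c), for large $u$ it is
\[ (y,u,z)\longmapsto\bigl(u,\iota(\psi^{-\log u}y,z)\bigr), \]
where $\psi$ is the Liouville flow of $F$.

Multiply the Liouville form by a small constant. The formula then holds for $u\geq\frac14$, with $F$ replaced by a rescaled copy as close to $\Lambda$ as we please. Collapsing the Reeb circles at $u=1$ gives $M$, with $[\omega]=f^*a$. The function $s$ extends by $1$ over the inner part. Enlarge each base disc $\Delta$ by a thin tail along $z=0$ which ends just beyond $u_0$. The resulting defects are tied to $s^{-1}(0)$.

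Construct $c$ as in Lemma \ref{lem:collapse}, using an $S^1$-equivariant identification of neighbourhoods, with $\{u\leq\frac34\}$ in the interior of $W$. In affine coordinates at the vertex we have $c=\varrho\Phi$ near $\del W$. Here $\Phi$ is an equivariant map to the unit sphere, and $\varrho\geq0$ is smooth and vanishes exactly on $W$. If $G_l$ is the leading term of $G$, then $G(c)/\varrho^l$ extends smoothly across $\del W$ by $G_l(\Phi)$.

On each level of $u$, the function $G_l(\Phi)$ is a positive section of $L^l$. It is homotopic to $s_2$ through positive sections: let $u\to1$, undo the Moser isotopy of Lemma \ref{lem:collapse}, and deform $G_l$ to the form of Step 3 through forms transverse to the strata. A function of weight $l$ which is a positive section on each level is positive, since its Reeb derivative vanishes at its zeros. So this homotopy joins $G_l(\Phi)$ to $s$ inside $W$.

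\smallskip\noindent\emph{Step 6: the homology of $S_0$.}
Up to a collar, $S_0$ is the union of the two zero sets of Step 4. The first is a compactified $k$-fold cover of $D\setminus B$, so it has no cohomology relative to its boundary below degree $m$. The second is
\[ C=\{(\rho,y)\in[0,1]\times Y:(1-\rho)s_1+\rho s_2=0\}. \]
By duality it remains to show that $H^j_c(C\cap\{\rho<1\})=0$ for $j<m$.

Project this space to $D$. As $l-k=1$, the projection is bijective over $D\setminus(B\cup B')$. The fibre is a circle over $B\setminus B'$ and is empty over $B'\setminus B$. Over $B\cap B'$ it is $S^1\times[0,1)$, which has no compactly supported cohomology. The group in question therefore lies in an exact sequence between $H^j_c(D\setminus B')$ and $H^{j-1}_c(B\setminus B')$. Both vanish by \eqref{eq:van}.
\end{proof}

\section{Raising the dimension}\label{sec:step}

We can now carry out the inductive step. Its second part says that a single hypersurface of degree $kl$ removes the defects of $k^n$ copies of $M$.

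\begin{Proposition}\label{prop:step}
Let $n\geq2$ and $x\in\Omega_{2n}(X;\eta)$, and suppose that $\Sm(x)$ is represented by a flagged manifold $D$. Then there is an integer $l$ with the following properties.
\begin{enumerate}
\item The class $\pi_l\cdot x$ is represented by a flagged manifold.
\item If $D$ is a model and $x=\nu\cdot[\PP^n]$, then for every $k\geq1$ there is a model with class $k^n\nu+\pi_{kl}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Take $M$ and $l$ from Proposition \ref{prop:tie}. In case (2) the piece $W$ is simply connected, so $M$ is a model with defects. In case (1) put $k=1$.

Let $\Theta=\{1,\dots,k\}^n\subset\C^n\subset\PP^n$. Form the fibre product $\widehat M$ of $k^n$ copies of $M$, with their vertices at the points of $\Theta$ and their flags otherwise generic. It is flagged by Lemma \ref{lem:product}. Its fibre over each point of $\Theta$ is a copy of $W$ with a rescaled form.

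Let $g_i$ be the homogenization of $\prod_{j=1}^k(y_i-j)$, where $y_1,\dots,y_n$ are the affine coordinates. The common zero set of the $g_i$ is $\Theta$, and they are local coordinates at each of its points. Put $G=G_l(g_1,\dots,g_n)$ for a generic form $G_l$ of degree $l$. By Bertini's theorem $G$ is transverse to all strata outside $\Theta$. At each point of $\Theta$ it satisfies the hypothesis of Proposition \ref{prop:tie}. We obtain a positive section $s$ of $L^{kl}$ over $\widehat M$, and all defects are tied to its zero set $S$.

Pull back a generic form $b$ of degree $2qkl$ and $n$ generic linear forms. Together with $s$ they form a positive system. Apply Lemma \ref{lem:artin} to the affine variety $\{G=0,\ b\neq0\}$. The system $\cH$ is pulled back from this variety, so it is trivial on each fibre. We find that $S\setminus Z$ has no homology above degree $n-1$ relative to the copies of $S_0$. These copies have none either, so $(S,Z)$ is a Lefschetz pair. The same lemma shows that its intersections with the linear sections are Lefschetz pairs.

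Now apply Proposition \ref{prop:remove} to $\widehat M$, and Proposition \ref{prop:genus} to its linear sections.
\end{proof}

\section{The Chern characters of models}\label{sec:models}

For $\nu=[\cE_1\to\cE_2]\in[\PP^n,G/U]$ write $\ch(\cE_1-\cE_2)=\sum_i\ch_i(\nu)\,a^i$. The classes obtained by adding genus satisfy
\begin{equation}\label{eq:cost}
\ch_i(\pi_d)=-(2^i-1)(q^i-1)\,d^i/i!\ <0\qquad(i\geq1).
\end{equation}
The aim of this section is to find models of every other sign.

\begin{Theorem}\label{thm:models}
The vectors $(\ch_2,\dots,\ch_n)$ of the $2n$-dimensional models generate $\R^{n-1}$ as a convex cone. Consequently the classes of models form a subgroup of $[\PP^n,G/O]$.
\end{Theorem}

Proposition \ref{prop:step}(2) will handle the components $\ch_i$ with $i<n$, since $k^i$ is small compared with $k^n$. The top component needs a different argument. We shall use hypersurfaces of bounded degree with many mutual tangencies.

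\subsection{Trading a tangency for a singular point}
Fix $l\geq2$ and $m=n-1\geq1$. Choose pairwise coprime integers $e_1,\dots,e_m>l$ with $\prod(e_i-1)\geq l(l-1)^m$, and put $h(y)=\sum y_i^{e_i}$.

Let $\Delta\times U\subset\C\times\C^m$ be the product of a disc and a ball about the origin, with a multiple of the standard symplectic form. Assume that $|h|$ is less than half the radius of $\Delta$ on $U$. Adding genus along $\{0\}\times U$ gives $\widehat\Delta\times U$ with a product form. The projection $z\colon\widehat\Delta\to\Delta$ collapses a surface $T$ of genus $(q-1)/2$. For small $\eps\neq0$, depending only on $\Delta\times U$, put
\[ P=\{h(y)+\eps=z\}\subset\widehat\Delta\times U. \]

\begin{Lemma}\label{lem:trade}
Let $q$ be large in terms of $l$ and $h$. Then $P$ can be changed in its interior to the zero set $P'$ of a section which is positive except at one point. Near that point the section is holomorphic for a K\"ahler structure, and its leading term is a smooth form of degree $l$. Both $P$ and $P'$ have homotopy dimension at most $m$, and the intersection form of $P$ is unimodular.
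\end{Lemma}

\begin{proof}
Give $y_i$ the weight $1/e_i$, and let $\cP$ be the space of polynomials of weighted degree less than $1$. Consider the $p\in\cP$ for which $\{h+p=0\}$ is singular. They form a hypersurface, which is irreducible because it is the image of an affine bundle over $\C^m$. The first homology group of its complement is thus $\Z$, detected by the linking number. A circle of constant polynomials has linking number $\prod(e_i-1)$.

For generic $\mu_i$ the holomorphic disc $w\mapsto w^l+\sum\mu_iy_i^l$, with $|w|$ small, meets this hypersurface only at $w=0$. The origin is the only singular point there, and the intersection number is $l(l-1)^m$. Add small transverse holomorphic discs until the total intersection number is $\prod(e_i-1)$. The boundaries of all these discs are then homologous in the complement to the circle of constants.

So if the genus of $T$ is large, there is a map $t\mapsto p_t$ from $T$ to $\cP$ which meets the hypersurface only in these discs. We may take it to be $-e^{i\vartheta}$ near $\del T$, where $\vartheta$ extends $\arg z$. Extend it over $\widehat\Delta$ by cutting it off radially, away from $T$.

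Put $p_t^\delta(y)=\delta\,p_t(\delta^{-1}\cdot y)$, using the weighted action. Let $\chi(y)$ be a cut-off function on $U$ which equals $1$ near $0$, and define
\[ s(t,y)=h(y)-z(t)+(1-\chi(y))\,\eps+\chi(y)\,p_t^\delta(y). \]
We have $\an{ds}=\an{d_ys}+\an{d_ts}$, and we check positivity on $s^{-1}(0)$ for small $\delta$.

Where $\chi\neq1$, the first term is bounded below by a positive constant. The second is at least $-o(1)$ as $\delta\to0$, because $\an{dz}\geq0$.

Where $\chi=1$ and $t\notin T$, the function $z-p^\delta_t$ is radial, non-zero and of non-decreasing modulus. So $\an{d_ts}\geq0$. Moreover $h(y)\neq0$ there, which gives $\an{d_ys}>0$.

Where $\chi=1$ and $t\in T$, put $y=\delta\cdot y'$. Up to a constant factor in the first term,
\[ \delta^{-2}\an{ds}=\sum_i\delta^{-2/e_i}\,|\del_i(h+p_t)(y')|^2+\an{d_tp_t(y')}. \]
Let $\mathsf r$ be the weighted norm of $y'$, so that $\mathsf r=O(\delta^{-1})$. For large $\mathsf r$ the sum is at least a constant times $\mathsf r^2$, while the last term is $o(\mathsf r^2)$. For bounded $\mathsf r$ the sum dominates as $\delta\to0$, except near the singular points of the fibres. Near those points $s$ is holomorphic in $(t,y)$. It is regular there except at $(w,y)=0$, where its leading term is a Fermat form of degree $l$.

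The space $P'$ retracts onto its part over a neighbourhood of $T$. That part is a family of Milnor fibres of homotopy dimension $m-1$, finitely many of them singular. It retracts onto its part over a graph, and so has homotopy dimension at most $m$.

If $F_h$ is the Milnor fibre of $h$, then $P\simeq U\cup_{F_h}(F_h\times T)$. Hence $P$ has homotopy dimension at most $m$, and $H_m(P)=H_{m-1}(F_h)\otimes H_1(T)$. The intersection form of $F_h$ is unimodular because the $e_i$ are pairwise coprime \cite[\S\S8--9]{Mi}. So that of $P$ is unimodular.
\end{proof}

\subsection{The top Chern character}

\begin{Proposition}\label{prop:top}
Let $n\geq2$, and let $\nu\in[\PP^n,G/U]$ be pulled back from $S^{2n}$. Then there are integers $q$ and $d$ such that for every $k\geq1$ there is a model with class $k2^{k-1}\nu+2^k\pi_d$.
\end{Proposition}

\begin{proof}
The class $x=\nu\cdot[\PP^n]$ satisfies $\Sm(x)=[\PP^m]$. Let $c\colon M\to\PP^n$, $W$ and $l$ be given by Proposition \ref{prop:tie} with $D=\PP^m$. Then $W$ is $m$-connected and is bounded by a sphere. Choose $h$ and $q$ as in Lemma \ref{lem:trade}, and put $d=\max e_i$.

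We index hypersurfaces by the vertices of a cube, as in the classical construction of point sets with many unit distances. Take generic points $y^1,\dots,y^k\in\C^m$ and generic numbers $\mu_1,\dots,\mu_k$. For $I\subset\{1,\dots,k\}$ let $S_I\subset\PP^n$ be the hypersurface of degree $d$ with affine equation
\[ z=\sum_{j\in I}\mu_j\,h(y-y^j). \]
Call $S_I$ even or odd according to the parity of $|I|$. For $j\notin I$, the hypersurfaces $S_I$ and $S_{I\cup\{j\}}$ have a common point over $y^j$, and no other $S_J$ passes through it. In local holomorphic coordinates there, the even one is $\{z=0\}$ and the odd one is $\{z=h(y)\}$. We have $2^k$ hypersurfaces and $k2^{k-1}$ such points.

Deform the K\"ahler form within its class so that it is a multiple of the standard form in these coordinates. Choose forms $b_I$ of degree $2qd$ and $n$ linear forms, none of which vanishes at these points. Then choose small disjoint neighbourhoods $\Delta\times U$ of the points.

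Add a small constant to the odd equations. Make a much smaller generic perturbation of all the forms, so that they define a divisor with normal crossings. Finally, use cut-off functions to undo the last perturbation in the neighbourhoods $\Delta\times U$. The result is a positive system which is isotopic to the algebraic one.

If we add genus along the $S_I$ one after another, then each step uses a Lefschetz pair, and the same holds on the linear sections. This follows from Lemma \ref{lem:artin}, because the fibre over a stratum of codimension $r$ is a product of at most $r$ spaces of homotopy dimension at most one. Carry out these steps for the even hypersurfaces only.

In each $\widehat\Delta\times U$ replace the piece $P$ of the odd hypersurface by $P'$. Identify a neighbourhood of its singular point holomorphically with a neighbourhood of the vertex of $\PP^n$, and replace it by its preimage under $c$. Give this preimage the form $c^*\omega+\kappa\,d(\chi\lambda_M)$. Here $\lambda_M$ is the primitive on $M\setminus D$, and $\chi$ is a cut-off function equal to $1$ near $W$. For small $\kappa$ this form is symplectic outside the cores of the defects, because $c$ is positive and is a diffeomorphism outside $W$.

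Each such replacement inserts the $m$-connected manifold $W$ in place of a ball. It preserves the connectivity conditions of a model and adds $\nu$ to the class. By Proposition \ref{prop:tie}, $P'$ extends over $W$ to a smooth piece $P''$ to which the new defects are tied. It satisfies $H_j(P'')=0$ for $j>m$.

We claim that the odd hypersurfaces still give Lefschetz pairs. Let $(S,Z)$ be one of the pairs before the modification. The local systems are trivial on the pieces $P$, whose intersection forms are unimodular. So $\bigoplus H_m(P)\to H_m(S\setminus Z)$ is injective, and $H_j(S\setminus Z,\bigcup P)=0$ for $j>m$. By excision the same holds for the modified pair relative to $\bigcup P''$, and the claim follows.

Applying Proposition \ref{prop:remove} to the odd hypersurfaces in turn removes all the defects and gives the required model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
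We argue by induction, the case $n=1$ being empty. Let $\ell$ be a linear functional which is non-negative on the vectors of all models. We must show that $\ell=0$.

The map $\pi_{2n}(G/U)\to\pi_{2n}(BU)$ has finite cokernel. So Proposition \ref{prop:top} applies to classes $\nu$ with $\ch_n(\nu)$ of either sign. Letting $k\to\infty$ shows that $\ell$ does not involve $\ch_n$.

Now let $D$ be a model of dimension $2n-2$. The obstruction to extending $\nu(D)$ over $\PP^n$ is additive and lies in the finite group $\pi_{2n-1}(G/U)$. By Lemma \ref{lem:product}, some product of copies of $D$ is therefore a model whose class extends to $\nu\in[\PP^n,G/U]$. Proposition \ref{prop:step}(2) and \eqref{eq:cost} give
\[ k^n\ell(\nu)+O(k^{n-1})\geq0\qquad\text{for all }k. \]
Thus $\ell$ is non-negative on the vector of $D$, and $\ell=0$ by induction.

By Lemma \ref{lem:product} the classes of models form a submonoid of $[\PP^n,G/O]$. This group is finitely generated, and rationally it is detected by the components $\ch_{2i}$. For each element $\nu$ of the submonoid, $-\nu$ is thus rationally a non-negative combination of elements of the submonoid. Clearing denominators and torsion gives $r\nu+\nu'=0$, with $r\geq1$ and $\nu'$ in the submonoid. Hence $-\nu=(r-1)\nu+\nu'$ lies in it too.
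\end{proof}

\section{Stable existence of symplectic structures}\label{sec:proofs}

We now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:main}]
After rescaling we may assume that $a=c_1(L)$. Take $q=9$, and let $x\in\Omega_{2n}(X;TX)$ be the class of the identity. We show by induction on $j\geq1$ that there is a sum $\pi$ of classes $\pi_d$ for which $\Sm^{n-j}(\pi\cdot x)$ has a flagged representative.

For $j=1$, take a surface representing $\Sm^{n-1}(x)$ and perform $0$-surgeries to make it connected and onto on $\pi_1$. The bundle $L$ has degree $a^n>0$ on it. The class $\pi_d$ restricted to this surface can be represented by a degree one normal map which adds at most one handle: surgery leaves only the Arf invariant. By \eqref{eq:cost}, the first Chern number of the resulting stable complex structure tends to $-\infty$ with $d$, and it is even. For large $d$ we can therefore add trivial handles until it equals the Euler characteristic. The stable complex structure is then that of an area form, and the surface is flagged.

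The inductive step is Proposition \ref{prop:step}(1), since the action commutes with $\Sm$. For $j=n$ we obtain a flagged manifold $N'$ representing $\pi\cdot x$.

Each $\pi_d$ is the class of a model. Indeed, we may apply Proposition \ref{prop:genus} and Lemma \ref{lem:artin} to generic forms on $\PP^n$. By Theorem \ref{thm:models} there is a model $Q$ such that $\nu(Q)+\pi$ vanishes in $[\PP^n,G/O]$. By Lemma \ref{lem:product}, $N=N'*Q$ is flagged and represents $(\nu(Q)+\pi)\cdot x$. So $N\to X$ is an $n$-connected degree one normal map with trivial normal invariant, and $[\omega]=f^*a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Suppose that $X$ satisfies the two conditions. The inequality $a^n>0$ is open, so we may take $a$ rational. Let $N$ be given by Theorem \ref{thm:main}. Then $N$ and $X$ are bordant normal $(n-1)$-smoothings in the normal $(n-1)$-type of $X$. By Kreck's theorem \cite[Theorem C and Corollary 3]{Kr} they are stably diffeomorphic.

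Conversely, stabilization does not affect $H^2$ or the $n$th powers of its elements. Suppose that $X\#g(S^n\times S^n)$ is stably complex. Then $X$ has a stable complex structure outside a disc. The obstruction to extending it is a sum of Whitehead products in $SO/U$. These vanish, since $SO/U$ is an $H$-space.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sum}]
For a model $Q$, the number $\ch_1(\nu(Q))$ equals $\chi(Q_1)-2\leq0$. Let $Q$ be the product of a model with class $\pi_1$ and a model inverse to it in $[\PP^n,G/O]$. Then $\ch_1(\nu(Q))=-K$ with $K>0$.

The product $N^t$ of $N$ with $t$ copies of $Q$ again satisfies the conclusion of Theorem \ref{thm:main}. Its Euler characteristic $c_n(N^t)$ is a polynomial in $t$ with leading term $(-Kt)^na^n/n!$. For large $t$ it follows that $N^t$ is stably diffeomorphic to a manifold $X\#g_t(S^n\times S^n)$ with the same Euler characteristic, where $g_t\to\infty$.

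Crowley and Sixt \cite[Theorem 1.1]{CS} proved the following cancellation theorem in dimensions $2n\geq6$, for polycyclic-by-finite fundamental groups. Two stably diffeomorphic manifolds with the same Euler characteristic are diffeomorphic, provided that one of them splits off a number of copies of $S^n\times S^n$ which depends only on the group. Hence $N^t\cong X\#g_t(S^n\times S^n)$ for all large $t$.
\end{proof}

\end{document}
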